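\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[subsection]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{introthm}{Theorem}
\renewcommand{\theintrothm}{\Alph{introthm}}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{notation}[thm]{Notation}
\newtheorem{construction}[thm]{Construction}
\renewcommand{\labelenumi}{(\roman{enumi})}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\oo}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\Qb}{\overline{\mathbb{Q}}}
\newcommand{\Qu}{\breve{\mathbb{Q}}_p}
\newcommand{\an}{\mathrm{an}}
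\newcommand{\dR}{\mathrm{dR}}
\newcommand{\inn}{\mathrm{in}}
\newcommand{\out}{\mathrm{out}}
\newcommand{\har}{\mathrm{har}}
\newcommand{\fil}{\mathrm{Fil}}
\newcommand{\gr}{\mathrm{gr}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\Sym}{\mathrm{Sym}}

\begin{document}

\title{On the purity of geometrically irreducible\\ de Rham local systems}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
An irreducible local system on a curve over a finite field is pure up to a twist. We show that the analogous statement fails for $p$-adic local systems over a $p$-adic field. In the first part, we construct, for every $p$, a $\Z_p$-family of geometrically irreducible de Rham local systems of rank two on a four-punctured line over $\Q_p$. On an open set their stalks are Tate modules of elliptic curves, but for a dense set of parameters some stalk violates weight-monodromy. We also give impure examples on $\PP^1\setminus\{0,1,\infty\}$ and on projective curves. In the second part, we prove that absolutely irreducible crystalline representations with Frobenius eigenvalues of two different weights occur, up to an unramified twist, in the fundamental group of $\PP^1\setminus\{0,1,\infty\}$.
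\end{abstract}

\tableofcontents

\section*{Introduction}

Let $K$ be a finite extension of $\Q_p$. Berger (\cite{Ber}) attached a differential module $\mathbb{N}_{\dR}(V)$ to a de Rham representation $V$ of $G_K$, and deduced that $V$ is potentially semistable. Thus $V$ has a Weil--Deligne representation, just as an $\ell$-adic representation does. Ohkubo extended both the monodromy theorem and the functor $\mathbb{N}_{\dR}$ to imperfect residue fields (\cite{Ohk13,Ohk15}), and asked for a theory over a general base. Much of that theory now exists. A $p$-adic local system on a connected smooth variety is de Rham as soon as one stalk is (\cite{LZ}). Monodromy theorems have been proved for projective curves by Diao--Moon--Yao (\cite{DMY}), and locally in every dimension by Du (\cite{Du}). These results describe the action of inertia on the stalks. The present paper concerns the relation between Frobenius and the monodromy operator.

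In characteristic $p$, this relation is completely understood. An irreducible local system on a curve over a finite field is pure up to a twist (\cite{Laf}, and \cite{Abe} for $p$-adic coefficients). By Deligne's theorem \cite[1.8.4]{Del}, it then satisfies weight-monodromy at every place. No hypothesis of geometric origin is needed.

There are reasons to hope for the same statement for $p$-adic local systems over $K$. Petrov (\cite{Pet23}) proved that geometric irreducibility alone forces such a local system to be de Rham up to a twist. With good reduction, the irreducible log crystalline ones of given rank and coefficient field are finite in number up to twists (\cite{LY}). Representations of Schottky groups do give continuous families on Mumford curves, but their stalks are trivial, hence pure. Our first theorem shows that purity nevertheless fails, already in rank two.

\begin{introthm}[Theorem~\ref{thm:four}]\label{A}
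Let $\lambda\in\Q_p^{\times}$ be sufficiently close to $0$, and let $X=\PP^1_{\Q_p}\setminus\{0,\lambda,1,\infty\}$. There are de Rham $\Z_p$-local systems $\LL_a$ of rank two on $X$, indexed by $a\in\Z_p$, with the following properties.
\begin{enumerate}
\item The determinant of $\LL_a$ is $\Z_p(1)$, and its geometric monodromy group is open in $SL_2(\Z_p)$. No two of the $\LL_a$ are geometrically isomorphic.
\item Outside a disc, $\LL_a$ is the Tate module of an analytic family of elliptic curves.
\item Some stalk of $\LL_a$ violates weight-monodromy if and only if $a$ is a rational number outside $[0,1]$.
\item For every finite extension $K/\Q_p$, every extension of $\Q_p$ by $\Q_p(1)$ over $K$, including the split one, is the stalk of $\LL_{-1}[1/p]$ at a point of $X(K)$.
\end{enumerate}
\end{introthm}

So purity, unlike the de Rham property, does not spread from one stalk to the others, and it is neither open nor closed in families.

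Here is the idea of the construction. Near a cusp $t=0$, the Tate module of a family of elliptic curves is the Kummer extension of a function $q(t)$ which vanishes at the cusp. We replace the factor $t$ of $q$ by the formal product $x^{1-a}(x-\lambda)^a$. This splits the cusp into two cusps whose widths are $p$-adic numbers. If one width is negative, the valuation of the Tate parameter passes through zero, and there the monodromy operator vanishes. For $\ell\ne p$, the new extension glues to the old one directly, because principal units have trivial $\ell$-adic Kummer class. For $\ell=p$ it does not, and we absorb the difference by moving the coordinate outside the disc.

Neither bad reduction of the curve nor the presence of punctures is needed.

\begin{introthm}[Theorems~\ref{thm:three} and \ref{thm:proj}]\label{B}\leavevmode
\begin{enumerate}
\item On $\PP^1_{\Q_p}\setminus\{0,1,\infty\}$, there is a geometrically irreducible de Rham local system, with determinant a power of $\Z_p(1)$, which has a stalk no twist of which is pure.
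\item There are a smooth projective curve over a finite extension of $\Q_p$ and a rank two local system on it, with determinant $\Z_p(1)$ and open geometric monodromy, such that all stalks are semistable and one stalk is $\Z_p(1)\oplus\Z_p$.
\end{enumerate}
\end{introthm}

In these examples the impurity comes from a reducible representation. Our second goal is to find irreducible ones. Let $\Pi$ be the geometric fundamental group of $\PP^1\setminus\{0,1,\infty\}$, and $\oo(\Pi)$ the ring of functions on its pro-algebraic completion over $\Qb_p$. Over a number field, Petrov (\cite{Pet21}) showed that every semisimple representation coming from geometry occurs in $\oo(\Pi)$, and reformulated the Fontaine--Mazur conjecture in terms of this ring. One can ask which representations of a local Galois group occur. Let $V_k$ be the irreducible two-dimensional crystalline representation of $G_{\Q_p}$ with Hodge jumps $0,k+1$ and Frobenius eigenvalues $p^{k/2}$, $p^{k/2+1}$. It violates the Ramanujan bound, so no twist of it is attached to a cusp form.

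\begin{introthm}[Theorem~\ref{thm:irr}]\label{C}
Let $1\le k\le p-1$. For some finite extension $K/\Q_p$, an unramified twist of the absolutely irreducible representation $V_k|_{G_K}$ occurs in $\oo(\Pi)$.
\end{introthm}

We find $V_k$ in the cohomology of a Shimura curve, after twisting the usual coefficients by a bounded representation of its Schottky group. The twist is designed so that the monodromy operator acquires an extra kernel.

Several ingredients have antecedents. Mochizuki glued copies of the Legendre family at their cusps in his theory of ordinary curves (\cite{Moc}). Lam and Litt classified the complex local systems with the local monodromies of Theorem~\ref{A} (\cite{LL}; see Remark~\ref{rem:LL}). Chiarellotto--Coleman--Di Proietto--Iovita observed that the monodromy operator of a curve can have an unexpectedly large kernel for unipotent coefficients (\cite{CCDI}). Our lattices on the tree are those of Teitelbaum and Breuil (\cite{Tei,Bre}). The proof of Proposition~\ref{prop:harm} is a linear version of M.~Hall's completion of partial permutations (\cite{Hall}).

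We should say what is not proved. We fall short of determining the local Galois representations which occur in $\oo(\Pi)$. In particular, we do not know whether every irreducible de Rham representation whose Frobenius eigenvalues are Weil numbers occurs. Our examples do not bear on the weight-monodromy conjecture for varieties, nor on the Fontaine--Mazur conjecture over number fields. They do show that weight-monodromy for irreducible local systems cannot follow from the action of a decomposition group at $p$ alone.

\section*{Structure of the paper}
In \S~\ref{sec:pre}, we collect what we need on purity, on local systems over rigid curves, and on Kummer extensions.

In \S~\ref{sec:split}, we split a cusp of the Legendre family, and prove Theorems~\ref{A} and \ref{B}~(i).

In \S~\ref{sec:proj}, we close up the cusps of a modular curve, and prove Theorem~\ref{B}~(ii).

In \S~\ref{sec:irr}, which does not use \S\S~\ref{sec:split}, \ref{sec:proj}, we prove Theorem~\ref{C}.

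\section*{Convention}
We fix a prime $p$ and embeddings $\Qb\subset\Qb_p\subset\C_p$. The valuation $v$ of $\C_p$ satisfies $v(p)=1$, and $|\cdot|=p^{-v(\cdot)}$. Radii of discs lie in $p^{\Z}$. The letter $K$ denotes a finite extension of $\Q_p$, and $\Qu$ the completion of the maximal unramified extension of $\Q_p$.

A local system is a lisse sheaf of finite free $\Z_p$-modules. Stalks are taken at closed points, and are viewed as Galois representations. The adjectives de Rham, semistable, crystalline and pure refer to the objects obtained by inverting $p$. The expressions ``geometrically irreducible'' and ``geometrically isomorphic'' refer to representations of the geometric fundamental group over $\Qb_p$.

\section{Preliminaries}\label{sec:pre}
This section contains standard facts and three easy lemmas.

\subsection{Pure representations}\label{subsec:pure}
Let $q_K$ be the order of the residue field of $K$.

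\begin{dfn}
Let $V$ be a de Rham representation of $G_K$, and $M_\bullet$ the monodromy filtration of its Weil--Deligne representation. We say that $V$ is pure, or satisfies weight-monodromy, if there is $w\in\Z$ such that the eigenvalues of a geometric Frobenius on $\gr^M_i$ are $q_K$-Weil numbers of weight $w+i$ for all $i$.
\end{dfn}

Direct summands of a pure Weil--Deligne representation are pure of the same weight. The $p$-adic weight-monodromy conjecture asserts that the cohomology groups of a smooth projective variety over $K$ are pure. It is known for abelian varieties (see \cite{CI99}).

\begin{lem}\label{lem:impure}
Let $V$ be a de Rham representation of $G_K$. Assume that $V$ has a two-dimensional crystalline direct summand whose Frobenius eigenvalues have ratio $q_K$. Then $V\otimes V'$ is not pure for any non-zero de Rham representation $V'$.
\end{lem}
\begin{proof}
The Weil--Deligne representation of $V\otimes V'$ has a direct summand $R\oplus R(1)$ with $R\neq0$. The representations $R$ and $R(1)$ cannot be pure of the same weight.
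\end{proof}

\subsection{Local systems on rigid curves}\label{subsec:rigid}
For a connected rigid space $Z$ over $K$ or $\C_p$, let $\pi_1(Z)$ be the profinite group which classifies finite \'etale coverings (\cite{dJ}). Local systems on $Z$ are continuous representations of $\pi_1(Z)$, and they glue along admissible coverings. We use the following two results.

\begin{thm}\label{thm:cited}
Let $X$ be a smooth geometrically connected variety over $K$.
\begin{enumerate}
\item \textup{(\cite{Lut})} We have $\pi_1(X^{\an})=\pi_1(X)$, and likewise over $\C_p$.
\item \textup{(\cite{LZ})} A local system on $X$ with one de Rham stalk is de Rham.
\end{enumerate}
\end{thm}

Let $B$ be a smooth projective geometrically connected curve over $K$, and $Y\subset B$ a dense open subset. Choose some $K$-points of $B\setminus Y$ and a local parameter at each. For small $r$, let $Y_r\subset Y^{\an}$ be the complement of the open discs of radius $r$ around these points. It is geometrically connected.

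\begin{lem}\label{lem:mono}
Let $\LL$ be a local system on $Y$ with geometric monodromy group $G$. For all sufficiently small $r$, the map $\pi_1(Y_{r,\C_p})\to G$ is surjective.
\end{lem}
\begin{proof}
Since $G$ is a compact $p$-adic Lie group, its Frattini subgroup $\Phi$ is open. It suffices to prove the surjectivity onto the finite group $G/\Phi$. We use a common base point. The images increase as $r$ decreases, so they are eventually equal to a subgroup $H$. The $G/\Phi$-covering of $Y_{\C_p}$ then reduces to $H$ over each $Y_{r,\C_p}$, compatibly in $r$. These spaces form an admissible covering of $Y_{\C_p}^{\an}$, so it reduces to $H$ over $Y_{\C_p}^{\an}$. As the covering is connected, we get $H=G/\Phi$.
\end{proof}

\subsection{Kummer local systems}\label{subsec:kummer}
Let $Z$ be a connected rigid space over $K$ or $\C_p$.

\begin{notation}
Extracting $p$-power roots gives a homomorphism
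\[
\kappa:\oo(Z)^{\times}\to H^1(\pi_1(Z),\Z_p(1))=\varprojlim_nH^1(\pi_1(Z),\mu_{p^n}).
\]
For an element $\xi$ of the $\Z_p$-module on the right, let $\cK(\xi)$ be the extension of $\Z_p$ by $\Z_p(1)$ with class $\xi$. If $q\in\oo(Z)^\times$ satisfies $|q|<1$, the Tate module of the Tate curve $\mathrm{Tate}(q)$ is $\cK(\kappa(q))$ (\cite[8.8]{KM}).

For $Z=\mathrm{Sp}(K)$, the group $H^1(G_K,\Z_p(1))$ is the $p$-adic completion of $K^\times$. The valuation extends to a $\Z_p$-linear map $v$ from this group to $\Q_p$.
\end{notation}

\begin{lem}\label{lem:kummer}\leavevmode
\begin{enumerate}
\item Let $Z=\mathrm{Sp}(K)$. Then $\cK(\xi)$ is semistable. It is pure if $v(\xi)\ne0$. If $v(\xi)=0$, it is crystalline and satisfies the hypothesis of Lemma~\ref{lem:impure}.
\item Let $Z$ be affinoid, and let $u\in\oo(Z)$ satisfy $|u-1|_{\sup}<1$. For $a\in\Z_p$, define $u^a$ by the binomial series. Then $\kappa(u^a)=a\kappa(u)$.
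\item If $h$ is a square in $\Z_p^\times$, there is an isomorphism $\cK(\xi)\cong\cK(h\xi)$ which induces the identity on the determinant $\Z_p(1)$.
\item Let $Z$ be a punctured disc over $\C_p$. Let $\xi=\sum_ia_i\kappa(u_i)$, where $a_i\in\Z_p$ and the $u_i$ are meromorphic at the centre. If $\cK(\xi)$ extends to the disc, in particular if $\xi=0$, then $\sum_ia_i\,\mathrm{ord}(u_i)=0$.
\end{enumerate}
\end{lem}
\begin{proof}
(i) An extension of $\Q_p$ by $\Q_p(1)$ is semistable with Frobenius eigenvalues $1$ and $q_K^{-1}$. Its monodromy operator vanishes exactly when its class comes from $\oo_K^\times$ (see \cite[Example~3.9]{BK}).

(ii) Write $a=a'+p^na''$ with $a'\in\Z$. Then $u^a/u^{a'}$ is the $p^n$-th power of $u^{a''}$, so the formula holds modulo $p^n$.

(iii) Write $h=b^2$, and conjugate the representation by $\mathrm{diag}(b,b^{-1})$.

(iv) Fix $n$, choose integers $a_i'\equiv a_i\bmod p^n$, and put $u=\prod_iu_i^{a_i'}$. On a smaller disc, the extension of $\cK(\xi)/p^n$ is trivial. Hence $u$ is a $p^n$-th power on a small circle around the centre. A unit on a circle has a unique dominant monomial, whose degree is additive in the unit. For $u$ this degree is $\mathrm{ord}(u)$, so $p^n$ divides $\mathrm{ord}(u)$.
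\end{proof}

\section{Splitting a cusp}\label{sec:split}
In this section, $\cE$ denotes the elliptic curve
\[
\eta^2=\zeta(\zeta+1)(\zeta+t)
\]
over the $t$-line $Y=\PP^1_{\Q_p}\setminus\{0,1,\infty\}$. It is a constant twist of the Legendre family. In particular, the geometric monodromy group $G$ of $T_p\cE$ is open in $SL_2(\Z_p)$.

\subsection{The Legendre family near a cusp}\label{subsec:legendre}
We first choose the circle along which we will glue. Write $|\cdot|_r$ for the Gauss norm on the circle of radius $r$.

\begin{lem}\label{lem:radius}
There are a radius $r<|16|$ and an analytic function $\theta$ on the disc $|t|\le r$, with $|\theta|_r<1$, such that:
\begin{enumerate}
\item On $0<|t|\le r$, we have $\cE\cong\mathrm{Tate}(q)$ with $q(t)=\bigl(t(1+\theta(t))/16\bigr)^2$.
\item The geometric monodromy group of $T_p\cE$ on $\{|t|\ge r\}\setminus\{1,\infty\}$ is $G$.
\end{enumerate}
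\end{lem}
\begin{proof}
We have $j(\cE)=256(t^2-t+1)^3/(t^2(t-1)^2)$. So the Tate parameter $q=j^{-1}+744j^{-2}+\cdots$ is analytic near $t=0$, and $q=(t/16)^2(1+O(t))$. On a small disc it therefore has the stated form.

The curves $\cE$ and $\mathrm{Tate}(q)$ differ by the quadratic twist by the ratio of their invariants $c_6/c_4$. At $t=0$, the pair $(c_4,c_6)$ is $(16,-64)$ for $\cE$ and $(1,-1)$ for the Tate curve. The ratio thus takes the value $4$ at $t=0$, and is a square on a small disc. This proves (i). After shrinking $r$, we get (ii) from Lemma~\ref{lem:mono}.
\end{proof}

\begin{notation}
Fix such an $r$, and fix $\lambda\in\Q_p$ with $0<|\lambda|<r$. Let $X=\PP^1_{\Q_p}\setminus\{0,\lambda,1,\infty\}$, with coordinate $x$. We put
\[
X_{\inn}=\{|x|\le r\}\setminus\{0,\lambda\},\quad X_{\out}=\{|x|\ge r\}\setminus\{1,\infty\},\quad C=\{|x|=r\}.
\]
Then $X_{\inn}$ and $X_{\out}$ form an admissible covering of $X^{\an}$, with intersection $C$.

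Let $R_{\inn}$ be the space of analytic functions on the disc $|x|\le r$. Let $R_{\out}$ be the space of analytic functions on the disc $|x|\ge r$, including $\infty$, which vanish at $x=1$. For $F=\sum_nc_nx^n\in\oo(C)$, put
\[
F_{\out}=\sum_{n<0}c_n(x^n-1),\qquad F_{\inn}=F-F_{\out}.
\]
This gives a decomposition $\oo(C)=R_{\out}\oplus R_{\inn}$, in which both projections have norm at most $1$.
\end{notation}

\subsection{Construction of $\LL_a$}\label{subsec:const}
The following factorization makes the gluing possible.

\begin{prop}\label{prop:factor}
Let $a\in\Z_p$. There are $g\in R_{\out}$ and $h\in R_{\inn}$, with $|g|_r,|h|_r<1$, such that $f(x)=x(1+g(x))$ satisfies
\[
f\cdot(1+\theta(f))=x\,(1-\lambda/x)^a\,(1+h)\quad\text{on }C.
\]
Moreover, $f$ is an automorphism of the disc $|x|\ge r$ which fixes $1$ and $\infty$ and preserves $C$.
\end{prop}
\begin{proof}
Put $\psi=(1-\lambda/x)^a$ and $\varepsilon=\max(|\theta|_r,|\lambda|/r)<1$. The binomial coefficients of $a$ lie in $\Z_p$, so $|\psi-1|_r\le\varepsilon$. After division by $x$, the equation reads $g-h=F(g,h)$, where
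\[
F(g,h)=(\psi-1)(1+h)-(1+g)\,\theta(x(1+g)).
\]
Consider the ball $|g|_r,|h|_r\le\varepsilon$ in $R_{\out}\oplus R_{\inn}$. On this ball we have $|F(g,h)|_r\le\varepsilon$. Since $|(1+g)^n-(1+g')^n|_r\le|g-g'|_r$ for all $n\ge0$, the map $F$ is $\varepsilon$-Lipschitz there. Hence
\[
(g,h)\mapsto\bigl(F(g,h)_{\out},\,-F(g,h)_{\inn}\bigr)
\]
is a contraction of the ball, and its fixed point solves the equation.

In the coordinate $w=1/x$, the map $f$ is $w\mapsto w(1+g)^{-1}$. It reduces to the identity on the disc $|w|\le1/r$, so it is an automorphism. It preserves $|w|$, and it fixes $1$ because $g(1)=0$.
\end{proof}

\begin{construction}\label{const:L}
Let $f$ and $h$ be given by the fixed point above. On $X_{\inn}$, we define
\begin{equation}\label{eq:xi}
\xi_a=2(1-a)\,\kappa(x)+2a\,\kappa(x-\lambda)+2\,\kappa\bigl((1+h)/16\bigr).
\end{equation}
By Proposition~\ref{prop:factor} and Lemma~\ref{lem:kummer}~(ii), the restriction of $\xi_a$ to $C$ is $\kappa(q\circ f)$. By Lemma~\ref{lem:radius}~(i), the local systems $\cK(\xi_a)$ on $X_{\inn}$ and $f^*T_p\cE$ on $X_{\out}$ are therefore isomorphic on $C$. We glue them. By Theorem~\ref{thm:cited}~(i), the result is a local system $\LL_a$ on the algebraic curve $X$.
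\end{construction}

\subsection{The stalks of $\LL_a$}\label{subsec:stalks}
We now prove Theorem~\ref{A}.

\begin{thm}\label{thm:four}\leavevmode
\begin{enumerate}
\item The local system $\LL_a$ is de Rham, its determinant is $\Z_p(1)$, and its geometric monodromy group is open in $SL_2(\Z_p)$. If $\LL_a$ and $\LL_b$ are geometrically isomorphic, then $a=b$.
\item On $X_{\out}$, it is the Tate module of $f^*\cE$.
\item If $a$ or $1-a$ is a negative rational number, then infinitely many stalks of $\LL_a$ satisfy the hypothesis of Lemma~\ref{lem:impure}. Otherwise all stalks are pure.
\item Every extension of $\Q_p$ by $\Q_p(1)$ over $K$ is isomorphic, as a representation of $G_K$, to the stalk of $\LL_{-1}[1/p]$ at a point of $X(K)$.
\end{enumerate}
\end{thm}
\begin{proof}
Assertion (ii) holds by construction.

(i) By (ii) and Theorem~\ref{thm:cited}~(ii), $\LL_a$ is de Rham. The determinant is $\Z_p(1)$ on both pieces. On the connected circle $C$, the two identifications differ by a constant unit, which we absorb on one piece. The geometric monodromy group thus lies in $SL_2(\Z_p)$. It contains $G$ by Lemma~\ref{lem:radius}~(ii), since $f$ maps $X_{\out}$ isomorphically onto $\{|t|\ge r\}\setminus\{1,\infty\}$.

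Assume that $\LL_a$ and $\LL_b$ are geometrically isomorphic. Then they are so over $\Q_p$. We restrict them to $X_{\inn,\C_p}$. The numbers $1-a$ and $a$ are not both zero, so $\xi_a$ is not torsion there by Lemma~\ref{lem:kummer}~(iv). The same holds for $\xi_b$. An isomorphism of non-split extensions preserves the invariant line. Hence $m\xi_a=m'\xi_b$ for some non-zero $m,m'\in\Z_p$. Applying Lemma~\ref{lem:kummer}~(iv) at $0$ and at $\lambda$, we get $m(1-a)=m'(1-b)$ and $ma=m'b$. It follows that $m=m'$ and $a=b$.

(iii) The stalks on $X_{\out}$ are pure by (ii). Let $x$ be a closed point of $X_{\inn}$. By \eqref{eq:xi}, we have
\[
\tfrac12v(\xi_a(x))=(1-a)\,v(x)+a\,v(x-\lambda)-v(16).
\]
If $|x|>|\lambda|$, this is $v(x/16)>0$. If $|x|\le|\lambda|$, put $d_0=v(x/\lambda)$ and $d_1=v(x/\lambda-1)$. These are non-negative rational numbers, and at least one of them is zero. Each such pair is attained at infinitely many closed points. We find
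\[
\tfrac12v(\xi_a(x))=v(\lambda/16)+(1-a)\,d_0+a\,d_1 .
\]
Since $v(\lambda/16)$ is a positive integer, the right side vanishes for some pair exactly when $a$ or $1-a$ is a negative rational number. We conclude by Lemma~\ref{lem:kummer}~(i).

(iv) We have $\xi_{-1}=2\kappa(Q)$, where
\[
Q(x)=\frac{x^2(1+h(x))}{16(x-\lambda)}.
\]
Let $w\in K$ with $|w|\ge1$. On the disc $|x|\le|\lambda|$ of $K$, the map $x\mapsto\lambda+x^2(1+h(x))/(16w)$ is a contraction, with constant at most $|\lambda/16|$. Its fixed point $x_w$ is different from $0$ and $\lambda$, and $Q(x_w)=w$. So the stalk at $x_w$ is $\cK(2\kappa(w))$.

The space $H^1(G_K,\Q_p(1))$ is spanned by $\kappa(p)$ and the classes of principal units. Hence each of its elements has a multiple by $\Q_p^\times$ of the form $\kappa(p^{-n}u)$, with $n\ge0$ an integer and $u$ a principal unit. We take $w=p^{-n}u$.
\end{proof}

We say that a local system on $X$ is of geometric origin if, on a dense open subset of $X_{\Qb_p}$, it is a subquotient of $R^i\pi_*\Qb_p$ for a smooth projective morphism $\pi$.

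\begin{cor}\label{cor:geom}
Only countably many $\LL_a$ are of geometric origin. If $a$ is a negative rational number, then $\LL_a$ does not arise in this way from an abelian scheme. It is then not of geometric origin at all if the $p$-adic weight-monodromy conjecture holds.
\end{cor}
\begin{proof}
Identify $\Qb_p$ with $\C$. An irreducible local system of geometric origin gives a representation of the topological fundamental group which is defined over $\Qb$. There are countably many of these, so the first assertion follows from Theorem~\ref{thm:four}~(i).

Suppose that $\LL_a$ occurs in $R^i\pi_*\Q_p$. We may assume that $\pi$ is defined over some $K$. By Deligne's semisimplicity theorem, the geometric $\LL_a$-isotypic part is a direct summand of $R^i\pi_*\Q_p$ over $K$. It has the form $\LL_a\otimes V'$, where $V'$ is a non-zero de Rham representation of $G_K$. By Theorem~\ref{thm:four}~(iii) and Lemma~\ref{lem:impure}, the group $H^i$ of some fibre of $\pi$ is not pure.
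\end{proof}

\begin{rem}\label{rem:LL}
For $a\ne0,1$, the local monodromy of $\LL_a$ is unipotent at $0,\lambda,1$, and the negative of a unipotent at $\infty$. Lam and Litt (\cite{LL}) obtain the complex local systems of this type, by middle convolution, from characters of the elliptic curve branched at the four punctures. For our $\lambda$, that curve is a form of a Tate curve. This suggests a second description of $\LL_a$ by characters of its Schottky group. We neither prove nor use such a description.
\end{rem}

\subsection{Application: The thrice-punctured line}\label{subsec:three}
In this subsection, we take $\lambda=m/(m+1)$, where $m\ge2$ is a power of $p$ with $|m|<r$. The polynomial
\[
\beta(x)=\frac{x^m(1-x)}{\lambda^m(1-\lambda)}
\]
has critical points $0,\lambda,\infty$, with values $0,1,\infty$. So it defines a finite \'etale covering $\beta:X'\to Y$ of degree $m+1$, where $X'=\beta^{-1}(Y)\subset X$.

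\begin{thm}\label{thm:three}
For $a\ne0$, the local system $\beta_*\LL_a$ on $\PP^1_{\Q_p}\setminus\{0,1,\infty\}$ is de Rham and geometrically irreducible, with determinant $\Z_p(m+1)$. For $a=-1$, it has a stalk at a $\Q_p$-point no twist of which is pure.
\end{thm}
\begin{proof}
The stalks are sums of representations induced from de Rham ones. As $\LL_a$ has even rank, the determinant is the transfer of $\Z_p(1)$, namely $\Z_p(m+1)$.

We work over $\Qb_p$ to prove the irreducibility. The monodromy group of $\beta$ is transitive and contains a cycle of length $m$, so it is doubly transitive. Hence the complement $Z$ of the diagonal in $X'\times_YX'$ is connected. The local system $\beta_*\LL_a$ is semisimple, and Mackey's formula gives
\[
\End(\beta_*\LL_a)=\End(\LL_a)\oplus\Hom_Z(\mathrm{pr}_1^*\LL_a,\mathrm{pr}_2^*\LL_a).
\]
Both pull-backs have open monodromy, so it suffices to see that they are not isomorphic. The fibre $\beta^{-1}(1)$ has $m\ge2$ points, and thus contains a point $y\in X$. Consider a puncture of $Z$ above $(\lambda,y)$. The local system $\mathrm{pr}_2^*\LL_a$ extends across it. The local system $\mathrm{pr}_1^*\LL_a$ does not, by \eqref{eq:xi} and Lemma~\ref{lem:kummer}~(iv).

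Finally, let $a=-1$. For $w\in\Z_p^\times$, let $x_w$ be as in the proof of Theorem~\ref{thm:four}~(iv). These points are distinct, so some $x_w$ lies in $X'$. The stalk at $\beta(x_w)$ has the direct summand $\cK(2\kappa(w))$, and Lemma~\ref{lem:impure} applies.
\end{proof}

\section{Closing the cusps}\label{sec:proj}
A pole of the Tate parameter cannot be filled in, nor can a zero. However, we can join them by a handle, if we allow the Kummer class to be multiplied by a unit along the handle. This leads to projective examples.

\subsection{Construction of the curve}\label{subsec:curve}
Put $n=24p$, $h_1=1+2n$ and $h_2=1-n$. Both $h_i$ are squares in $\Z_p^\times$, and $h_1+h_2-2=n$.

\begin{notation}
Assume that $\mu_n\subset K$. Let $B$ be a geometrically connected component of the compactified modular curve of full level $n$, and $\cE_n$ the universal elliptic curve. Each cusp is $K$-rational, and has an analytic local parameter $z$ such that $\cE_n\cong\mathrm{Tate}(z^n)$ near the cusp (\cite[Chapter~10]{KM}).

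On an auxiliary projective line, choose distinct points $\alpha_1,\alpha_2,\beta_1,\beta_2\in K$, and put
\[
P(x)=\frac{(x-\beta_1)^{h_1}(x-\beta_2)^{h_2}}{(x-\alpha_1)(x-\alpha_2)}.
\]
After enlarging $K$, there are analytic local parameters $u_i$ at $\alpha_i$, $w_i$ at $\beta_i$, and $w_0$ at $\infty$, in which $P$ is equal to $u_i^{-1}$, $w_i^{h_i}$, and $w_0^{-n}$ respectively.

Choose $\rho<1$ so small that all these parameters are coordinates on disjoint discs of radius larger than $\rho$. Let $B^\circ$ be the complement in $B^{\an}$ of the open discs of radius $\rho$ around the cusps. Let $W$ be the complement in the auxiliary line of the five open discs of radius $\rho$. By Lemma~\ref{lem:mono}, we may assume that $T_p\cE_n$ has open geometric monodromy on $B^\circ$.

For a large positive integer $N$ divisible by $h_1h_2$, put
\[
\tau_0=p^N,\qquad c=p^{nN},\qquad\tau_i=p^{nN(h_i-1)/h_i}\quad(i=1,2).
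\]
All exponents are positive, and $v(\tau_2)=(1+\frac1{n-1})v(c)$. So for $N$ large we have
\begin{equation}\label{eq:size}
|\tau_0|,|\tau_1|,|\tau_2|<\rho^2,\qquad|\tau_2|/\rho<|c|<\rho.
\end{equation}
For $j=0,1,2$, let $A_j$ be the annulus $|\tau_j|/\rho\le|u|\le\rho$.
\end{notation}

\begin{construction}\label{const:curve}
For each cusp of $B$, take a copy of $W,A_0,A_1,A_2$, and glue along boundary circles as follows.
\begin{itemize}
\item The outer circle of $A_0$ is attached to $B^\circ$ by $z=u$. Its inner circle is attached to $W$ by $w_0=\tau_0/u$.
\item For $i=1,2$, the outer circle of $A_i$ is attached to $W$ by $u_i=u$. Its inner circle is attached to $W$ by $w_i=\tau_i/u$.
\end{itemize}
This is the usual smoothing of a connected nodal curve, with parameters $\tau_j$. The result is a smooth proper geometrically connected rigid curve, hence a projective curve $X_n$ over $K$ (see \cite[Chapters~4, 5]{FvdP}).
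\end{construction}

\subsection{The local system}\label{subsec:projlocal}

\begin{thm}\label{thm:proj}
There is a local system of rank two on $X_n$, with determinant $\Z_p(1)$ and geometric monodromy group open in $SL_2(\Z_p)$, such that all stalks are semistable and the stalk at some $K$-point is $\Z_p(1)\oplus\Z_p$.
\end{thm}
\begin{proof}
We take $T_p\cE_n$ on $B^\circ$, and the following local systems on the other pieces:
\[
\cK(\kappa(cP))\text{ on }W,\qquad\cK(\kappa(u^n))\text{ on }A_0,\qquad\cK(\kappa(c/u))\text{ on }A_1\text{ and }A_2.
\]
On the outer circle of $A_0$, we have $z^n=u^n$. On its inner circle, we have $cP=c\,(u/\tau_0)^n=u^n$. On the outer circle of $A_i$, we have $cP=c/u$. So the local systems agree on these circles. On the inner circle of $A_i$, the relation $\tau_i^{h_i}=c^{h_i-1}$ gives
\[
cP=c\,(\tau_i/u)^{h_i}=(c/u)^{h_i},
\]
and we glue by Lemma~\ref{lem:kummer}~(iii). By Theorem~\ref{thm:cited}~(i), we obtain a local system on $X_n$.

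The gluings along the handles $A_1,A_2$ respect the determinants, and each $A_0$ separates the curve. Hence the determinant is $\Z_p(1)$. The geometric monodromy is already open on $B^\circ$.

The integer $n$ is divisible by $3$ and $4$, one of which is prime to $p$. By Raynaud's criterion (\cite[IX, 4.7]{SGA7}), every fibre of $\cE_n$ has semistable reduction. So the stalks on $B^\circ$ are semistable. The other stalks are semistable by Lemma~\ref{lem:kummer}~(i). By \eqref{eq:size}, the point $u=c$ lies in $A_2$, and the stalk there is $\cK(\kappa(1))=\Z_p(1)\oplus\Z_p$.
\end{proof}

\section{Irreducible impure representations}\label{sec:irr}
Throughout this section, let $1\le k\le p-1$ and $E=\Q_p(\sqrt p)$. Let $V_k$ be the crystalline $E$-representation of $G_{\Q_p}$ with
\begin{gather*}
D_{\mathrm{cris}}(V_k)=Ee_0\oplus Ee_1,\qquad\varphi e_0=p^{k/2}e_0,\qquad\varphi e_1=p^{k/2+1}e_1,\\
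\fil^0=Ee_0\oplus Ee_1,\qquad\fil^1=\fil^{k+1}=E(e_0+e_1),\qquad\fil^{k+2}=0.
\end{gather*}
The only proper non-zero $\varphi$-stable subobjects are the two slope components. They have Hodge degree $0$ and positive slope. This remains true after finite extensions of the base and of the coefficients. So the filtered module is weakly admissible, and $V_k|_{G_K}$ is absolutely irreducible for every $K$. By Lemma~\ref{lem:impure}, no twist of it is pure.

\subsection{Harmonic functions on the tree}\label{subsec:tree}
Let $\cT$ be the Bruhat--Tits tree of $SL_2(\Q_p)$, and $\Gamma\subset SL_2(\Q_p)$ a discrete, cocompact, torsion-free subgroup. It acts freely on the vertices and on the edges of $\cT$. We put $S=\Sym^k(E^2)$.

\begin{notation}
Let a vertex $s$ be represented by the lattice $\Lambda=g\Z_p^2$, with $g\in GL_2(\Q_p)$. We put
\[
L_s=p^{-k\,v(\det g)/2}\,\Sym^k(\Lambda\otimes\oo_E)\subset S.
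\]
This lattice depends only on $s$, and $\gamma L_s=L_{\gamma s}$ for $\gamma\in\Gamma$. We write $s'\sim s$ when $s'$ and $s$ are adjacent.
\end{notation}

\begin{lem}\label{lem:span}
For $s'\sim s$, we have $L_{s'}\subset p^{-k/2}L_s$. The sum of the $L_{s'}$ over any $p$ neighbours of $s$ is equal to $p^{-k/2}L_s$.
\end{lem}
\begin{proof}
We may assume that $s$ is the class of $\Z_p^2$. Its neighbours are the classes of the lattices $\Z_py+p\Z_p^2$, where $y$ runs through representatives of $\PP^1(\mathbb{F}_p)$. The corresponding $L_{s'}$ lies in $p^{-k/2}L_s$ and contains $p^{-k/2}y^k$. Since $k<p$, the binomial coefficients $\binom ki$ are units. By Vandermonde's determinant, any $k+1$ of the vectors $y^k$ form a basis of $L_s$. As $k+1\le p$, we obtain the lemma.
\end{proof}

\begin{prop}\label{prop:harm}
There are a finite free $\oo_E$-module $U$ with a linear action of $\Gamma$, and a non-constant $\Gamma$-equivariant function $\phi$ from the vertices of $\cT$ to $U\otimes_{\oo_E}S$, such that
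\[
\sum_{s'\sim s}\phi(s')=(p+1)\,\phi(s)\quad\text{for all }s.
\]
\end{prop}
\begin{proof}
For a vertex $s$, let $M_s$ be the module of integral solutions at $s$:
\[
M_s=\Bigl\{\bigl(y_s,(y_{s'})_{s'\sim s}\bigr)\in L_s\oplus\bigoplus_{s'\sim s}L_{s'}\ ;\ \sum_{s'\sim s}y_{s'}=(p+1)y_s\Bigr\}.
\]
It is free of rank $(p+1)(k+1)$. For an edge $e=\{s,s'\}$, put $M_e=L_s\oplus L_{s'}$. The projection $M_s\to M_e$ is surjective. Indeed, for any $y_s$ and $y_{s'}$, the element $(p+1)y_s-y_{s'}$ lies in $p^{-k/2}L_s$, and Lemma~\ref{lem:span} applies to the other $p$ neighbours.

Consequently, the dual module $M_e^\vee$ is a direct summand of both $M_s^\vee$ and $M_{s'}^\vee$. The complements are free of the same rank. Hence the identity of $M_e^\vee$ extends to an isomorphism $M_s^\vee\cong M_{s'}^\vee$. Since $\Gamma$ acts freely on the edges, we can choose these isomorphisms equivariantly. As $\cT$ is a tree, they identify all $M_s^\vee$ with one module $U$, on which $\Gamma$ acts.

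Let $\phi(s)\in U\otimes S=\Hom(M_s,S)$ be the map $y\mapsto y_s$. Then $\phi$ is equivariant. For $s'\sim s$, the map $\phi(s'):M_{s'}\to S$ factors through $M_e$. Under our identification, it therefore becomes the map $y\mapsto y_{s'}$ on $M_s$. So the required formula is the equation defining $M_s$. Finally, $\phi(s)\ne\phi(s')$ because $M_s\to M_e$ is surjective.
\end{proof}

\subsection{Cohomology of Mumford curves}\label{subsec:mumford}
In this subsection, we recall the comparison theorem in the form that we need. Let $\Omega$ be Drinfeld's half plane over $\Q_p$. The curve $X_\Gamma=\Gamma\backslash\Omega$ has a semistable model over $\Z_p$ with dual graph $\Gamma\backslash\cT$.

\begin{notation}
Let $A$ be a finite-dimensional representation of $\Gamma$ over $\Q_p$ or $E$. Let $\cF(A)$ be the convergent $F$-isocrystal on this model whose pull-back to $\Omega$ is $A\otimes\oo_\Omega$, with the trivial connection and Frobenius.

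Let $C_{\har}(A)$ be the space of antisymmetric $A$-valued functions on the oriented edges of $\cT$ whose sum over the edges leaving each vertex is zero. Each such function is the gradient $d\phi$ of a function $\phi$ on the vertices, unique up to a constant. If $d\phi$ is $\Gamma$-invariant, then $\gamma\mapsto\gamma\phi-\phi$ is a cocycle with values in $A$. This defines a map
\[
\delta:C_{\har}(A)^\Gamma\to H^1(\Gamma,A).
\]

We filter $\cF(\Q_p^2)$ by placing the tautological line in $\fil^1$. This induces filtrations on tensor and symmetric powers.
\end{notation}

\begin{thm}\label{thm:comparison}\leavevmode
\begin{enumerate}
\item \textup{(\cite{CI10}, \cite[\S\S~3, 4]{IS})} The $(\varphi,N)$-module $H^1_{\dR}(X_\Gamma,\cF(A))$ over $\Q_p$ sits in an exact sequence
\[
0\to H^1(\Gamma,A)\to H^1_{\dR}(X_\Gamma,\cF(A))\to C_{\har}(A)^\Gamma\to0.
\]
Frobenius acts by $1$ on the left term and by $p$ on the right term. Up to sign, $N$ is the map induced by $\delta$.
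\item \textup{(\v{C}erednik--Drinfeld; \cite{BC}, \cite[\S~5]{IS})} For a suitable $\Gamma$ and a finite unramified extension $K/\Q_p$, the curve $X_{\Gamma,K}$ is a component of a Shimura curve. It carries an abelian surface $\pi:\cA\to X_{\Gamma,K}$, which extends over the semistable model. The curve and $\cA$ descend to $\Qb$. Over $\Qu$, there is an isomorphism of filtered $F$-isocrystals
\[
\mathcal{H}^1_{\dR}(\cA)\cong\cF(\Q_p^2)\otimes M,
\]
where $M$ is constant of rank two and slope $1/2$, with the trivial filtration.
\item \textup{(\cite{Fal}, \cite{AI}; see \cite[\S~3]{IS})} Consider a proper semistable curve over the ring of integers of $\Qu$. If a local system on its generic fibre is associated with a filtered convergent $F$-isocrystal $\cF$, then its geometric $H^1$ is semistable, with filtered $(\varphi,N)$-module $H^1_{\dR}(\cF)$. For an abelian scheme, $R^1\pi_*\Z_p$ is associated with $\mathcal{H}^1_{\dR}$. Association is compatible with tensor products and with Zariski gluing on the model.
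\end{enumerate}
\end{thm}

From now on, $\Gamma$ and $K$ are as in (ii), and $U$ and $\phi$ are as in Proposition~\ref{prop:harm}. The finite quotients of $\Gamma$ give finite \'etale coverings of $X_\Gamma$. So $U$ defines a local system on $X_\Gamma$, which we again denote by $U$. It is obtained by gluing constant sheaves in the Zariski topology of the model. Hence it is associated with $\cF(U[1/p])$, endowed with the trivial filtration. We put
\[
\LL=U\otimes_{\Z_p}(R^1\pi_*\Z_p)^{\otimes k},\qquad H=H^1(X_{\Gamma,\Qb_p},\LL)[1/p].
\]
Then $H$ is an $E$-representation of $G_K$. Let $I\subset G_K$ be the inertia group, which is the absolute Galois group of $\Qu$.

\begin{prop}\label{prop:embed}
There is an $I$-equivariant injection $V_k\to H$.
\end{prop}
\begin{proof}
Put $A=U\otimes S$. Let $D$ be the filtered $(\varphi,N)$-module $H^1_{\dR}(X_\Gamma,\cF(A))$ with its Frobenius multiplied by $p^{k/2}$. By Theorem~\ref{thm:comparison}~(i), we have $D=D_0\oplus D_1$, where $\varphi=p^{k/2+i}$ on $D_i$, and
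\[
D_0=H^1(\Gamma,A),\qquad D_1\cong C_{\har}(A)^\Gamma .
\]

We first show that $D$ is weakly admissible. The representation $S$ is a direct summand of $(E^2)^{\otimes k}$. Over $\Qu$, the isocrystal $E\otimes M$ is a sum of two copies of the rank one isocrystal with Frobenius $\sqrt p$. By Theorem~\ref{thm:comparison}~(ii), (iii), the module $\Qu\otimes D$ is therefore a direct summand of $D_{\mathrm{st}}(H|_I)$. So it is weakly admissible, and so is $D$.

Next, we show that $\dim D_0=\dim D_1$. These spaces are $H^1(\Gamma,A)$ and $H_1(\Gamma,A)$. By comparing Euler characteristics, it suffices to prove $A^\Gamma=A_\Gamma=0$. The group $\Gamma$ is Zariski dense in $SL_2$ and contains a hyperbolic element. Since $k\ge1$, it acts irreducibly on $S\cong S^\vee$, with unbounded image. So $S$ has no non-zero equivariant map to $U[1/p]$ or to its dual, which is what we need.

We now examine the filtration. For $1\le i\le k$, the connection induces an isomorphism $\gr^i\cF(A)\to\gr^{i-1}\cF(A)\otimes\Omega^1$. Hence the Hodge filtration of $D$ can jump only at $0$ and $k+1$. Put $F=\fil^{k+1}D$. The equality of the Hodge and Newton degrees of $D$ reads
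\[
(k+1)\dim F=\tfrac k2\dim D_0+(\tfrac k2+1)\dim D_1=(k+1)\dim D_1 .
\]
Any line in $D_0$ is a subobject of slope $k/2<k+1$, so weak admissibility gives $F\cap D_0=0$. It follows that the projection $F\to D_1$ is an isomorphism.

Let $e_1\in D_1$ correspond to $d\phi$. By Proposition~\ref{prop:harm}, $d\phi$ is a non-zero element of $C_{\har}(A)^\Gamma$. Since $\phi$ itself is equivariant, we have $\delta(d\phi)=0$, that is, $Ne_1=0$. Let $e_0\in D_0$ be the element such that $e_0+e_1\in F$. If $e_0$ were zero, the line $Ee_1$ would be a subobject with Hodge degree $k+1$ and slope $k/2+1<k+1$. So $e_0\ne0$. The plane $Ee_0\oplus Ee_1$ is stable under $\varphi$, is killed by $N$, and meets $F$ in the line $E(e_0+e_1)$. It is thus isomorphic to $D_{\mathrm{cris}}(V_k)$. We extend scalars to $\Qu$ and use the full faithfulness of $D_{\mathrm{st}}$.
\end{proof}

\subsection{Occurrence in the fundamental group}\label{subsec:main}
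It remains to pass from $X_\Gamma$ to the thrice-punctured line. Here we follow Petrov (\cite{Pet21}).

\begin{dfn}
For a profinite group $\Delta$, let $\oo(\Delta)$ be the space of matrix coefficients of continuous finite-dimensional representations of $\Delta$ over $\Qb_p$. Assume that $G_K$ acts on $\Delta$. We say that a representation of $G_K$ occurs in $\oo(\Delta)$ if it is a subquotient of a finite-dimensional $G_K$-stable subspace. We put
\[
\Pi=\pi_1\bigl(\PP^1_{\Qb}\setminus\{0,1,\infty\},\overrightarrow{01}\bigr),
\]
where $\overrightarrow{01}$ is the standard tangential base point.
\end{dfn}

\begin{lem}[{cf. \cite[\S~3]{Pet21}}]\label{lem:belyi}
Let $Z$ be a connected smooth projective variety over $\Qb$ of positive dimension, and $z\in Z(\Qb)$. For a sufficiently large number field $F$, there is a $G_F$-equivariant injection $\oo(\pi_1(Z,z))\to\oo(\Pi)$.
\end{lem}
\begin{proof}
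By the theorems of Bertini and Lefschetz, there is a smooth curve $Z'\subset Z$ through $z$ whose fundamental group surjects onto that of $Z$. By Belyi's theorem (\cite{Bel}), there is a finite map $Z'\to\PP^1$, \'etale outside $0,1,\infty$, which sends $z$ to $0$. Choose a tangential base point at $z$ above $\overrightarrow{01}$. We obtain an open subgroup $\Pi'\subset\Pi$ and a surjection $\Pi'\to\pi_1(Z,z)$. It is $G_F$-equivariant if all data are defined over $F$.

We pull a function back to $\Pi'$ and extend it by zero to $\Pi$. This sends a matrix coefficient to a matrix coefficient of the induced representation.
\end{proof}

\begin{thm}\label{thm:irr}
Let $1\le k\le p-1$. There are a finite extension $K/\Q_p$ and an unramified character $\eta$ of $G_K$ such that $V_k|_{G_K}\otimes\eta$ occurs in $\oo(\Pi)$.
\end{thm}
\begin{proof}
We extend the coefficients to $\Qb_p$. By Proposition~\ref{prop:embed}, $\Hom_I(V_k,H)$ is a non-zero representation of the procyclic group $G_K/I$. An eigenvector gives an unramified character $\eta$ and an injection $V_k|_{G_K}\otimes\eta\to H$.

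Choose a point $x$ of the Shimura curve defined over $\Qb$. Enlarge $K$ so that $x$ is $K$-rational and lifts to $\Omega(K)$. Then $G_K$ acts trivially on the stalk of $U$ at $x$. Thus $\LL_x[1/p]$ is a sum of copies of $H^1(\cA_x)^{\otimes k}$, where $H^1$ denotes geometric $p$-adic cohomology.

Let $\Delta=\pi_1(X_{\Gamma,\Qb_p},x)$. Since $\Delta$ is topologically finitely generated, the continuous cocycles $\Delta\to\LL_x[1/p]$ form a finite-dimensional representation of $G_K$. It surjects onto $H$. The coordinates of a cocycle are matrix coefficients of the corresponding extension, so this representation embeds in $\oo(\Delta)\otimes\LL_x$. Being irreducible, $V_k|_{G_K}\otimes\eta$ is therefore a subquotient of a finite-dimensional subrepresentation of
\[
\oo(\Delta)\otimes H^1(\cA_x)^{\otimes k}.
\]
Elements of $H^1(\cA_x)$ are homomorphisms on the geometric fundamental group of $\cA_x$. Multiplying functions, we embed the above space in $\oo(\pi_1(Z,z))$, where $Z=X_\Gamma\times\cA_x^k$ is regarded as a variety over $\Qb$ and $z=(x,0)$. After enlarging $K$ once more, we conclude by Lemma~\ref{lem:belyi}.
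\end{proof}

\begin{rem}
The bound $k\le p-1$ is used only in Lemma~\ref{lem:span}. The weight-monodromy conjecture would prevent $V_k$ from being a direct summand of the cohomology of a smooth projective variety. We do not know whether it can be a subquotient.
\end{rem}

\section{Appendix: List of notation}
\begin{itemize}
\item[\S~\ref{subsec:kummer}]: $\kappa$, $\cK(\xi)$, $v(\xi)$.
\item[\S~\ref{subsec:legendre}]: $r$, $\theta$, $\lambda$, $X_{\inn}$, $X_{\out}$, $C$, $R_{\inn}$, $R_{\out}$.
\item[\S~\ref{subsec:const}]: $f$, $g$, $h$, $\xi_a$, $\LL_a$.
\item[\S~\ref{subsec:curve}]: $B^\circ$, $W$, $A_j$, $\tau_j$, $X_n$.
\item[\S~\ref{subsec:tree}]: $\cT$, $\Gamma$, $S$, $L_s$, $U$, $\phi$.
\item[\S~\ref{subsec:mumford}]: $X_\Gamma$, $\cF(A)$, $C_{\har}(A)$, $\delta$, $\cA$, $H$.
\item[\S~\ref{subsec:main}]: $\oo(\Delta)$, $\Pi$.
\end{itemize}

\end{document}
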